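# Global existence and scattering for the two-dimensional Euler–Poisson system without spatial decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that irrotational perturbations of the constant equilibrium of the two-dimensional electron Euler–Poisson system which are small in $H^s$, $s>5$, exist globally, stay bounded in $H^s$, and scatter in $H^s$. No weighted norm of the data is assumed finite, and the pressure law is general. The main new tool is a bilinear space-time estimate for the nonlinear solution, derived from a minimal velocity bound for its high frequencies.

## 1. Introduction

Consider, on $\mathbb R\times\mathbb R^2$,
$$\partial_tn+\nabla\cdot(nv)=0,\quad \partial_tv+v\cdot\nabla v+\frac{\nabla p(n)}n=\nabla\phi,\quad \Delta\phi=n-1,\quad \operatorname{curl}v=0. \tag{1.1}$$
The pressure $p$ is smooth near $1$ with $p'(1)>0$. After rescaling, $p'(1)=1$. Put $\rho=n-1$, $E=\nabla\phi$, $D=-i\nabla$, $\Lambda=\langle D\rangle$, and
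$$h=\Lambda|D|^{-1}\rho+i|D|^{-1}\nabla\cdot v,\qquad \|h\|_{H^s}\sim\|\rho\|_{H^s}+\|v\|_{H^s}+\|E\|_{L^2}.$$

### Previous results

Guo [G] constructed small global solutions in three dimensions. The best two-dimensional results known to me are the following.

- **Li and Wu [LW]** treat $p=n^3/3$. They assume that $h_0$ is small in $H^N$, $N\ge8$, that $x(1-\Delta)h_0$ is small in $L^{2+\delta}$, and that the free evolution is small in norms expressing $t^{-1}$ decay. They obtain a global solution with this decay, the bound $\|h(t)\|_{H^N}\lesssim\langle t\rangle^\delta$, and scattering in $H^{N-3/2}$.
- **Ionescu and Pausader [IP]** prove global existence for $p=n^2/2$, with $N=30$ and a weight of order $|x|$. They also allow the top norm to grow.
- **Hou and Yin [HY]** study quadratic quasilinear Klein–Gordon equations and remark that their results apply to (1.1). For data of size $\varepsilon$ in $H^{N+1}\times H^N$, $N\ge11$, they obtain the lifespan $e^{c/\varepsilon^2}$. For global existence they require $N\ge12$ and a weight $\langle x\rangle^\alpha$, $\alpha>0$. Their method builds on work of Zheng, who studied (1.1) on tori [Z].

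Global results without weights are known for semilinear Klein–Gordon equations with no derivatives in the nonlinearity (Schottdorf [Sc]) and for cubic quasilinear Schrödinger equations (Ifrim and Tataru [IT]). Neither covers (1.1), which is quadratic, quasilinear and nonlocal.

### The new result

**Theorem.** Let $5<s_0\le s$. There are $\varepsilon_0,C>0$, depending only on $p,s_0,s$, with the following property. If $h_0\in H^s(\mathbb R^2)$ and $\|h_0\|_{H^{s_0}}\le\varepsilon_0$, then (1.1) has a unique global solution $h\in C(\mathbb R;H^s)$ with $h(0)=h_0$. It satisfies
$$\sup_t\|h(t)\|_{H^s}\le C\|h_0\|_{H^s},\qquad \|h\|_{L^4(\mathbb R\times\mathbb R^2)}\le C\|h_0\|_{H^{s_0}},$$
and there are $h_\pm\in H^s$ such that $\|h(t)-e^{it\Lambda}h_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.

This improves the results above in three ways.

1. All localization assumptions are removed. For unweighted data the lifespan passes from $e^{c/\varepsilon^2}$ to infinity.
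2. The required regularity drops from $8$ to $s>5$.
3. The top norm stays bounded and scattering holds in that norm. This strengthens the conclusions of [LW, IP] even for their data.

No uniform decay rate is asserted, since there is none for $H^s$ data even for the linear flow. I do not claim that the exponent $5$ is optimal.

### Method

After a normal form, the energy at frequency $\lambda$ changes by terms like $\iint|h_\mu|^2|h_\lambda|^2$ with $\mu\lesssim\lambda$. Putting $h_\mu$ in $L^2_tL^\infty_x$ loses a logarithm of time, which is the source of the lifespan $e^{c/\varepsilon^2}$.

We use instead that frequency $\lambda\gg\mu$ travels faster than frequency $\mu$. We split time into $O(\mu^L)$ intervals, on each of which $h_\lambda$ obeys a minimal velocity estimate. A $TT^*$ argument with weight $|h_\lambda|^2$ recombines these intervals at a cost of $\log 2\mu$, uniformly in $\lambda$ and in time.

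Several ingredients are borrowed:

- normal forms [Sh] and their quasilinear versions [HITW];
- conjugation by a paradifferential flow [BD];
- subdivision of time in Strichartz estimates [BC, Tat];
- frequency envelopes [Tao], and their use to bootstrap bilinear bounds [IT];
- propagation observables from quantum scattering theory [SS, Gr].

## 2. Preliminaries

The letters $\lambda,\mu,\nu$ denote elements of $\{1,2,4,\dots\}$. Fix a smooth radial cutoff $\varphi$, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. Let $P_{\le\lambda}=\varphi(D/\lambda)$, $P_1=P_{\le1}$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\ge2$, and $f_\lambda=P_\lambda f$. Write $f^+=f$, $f^-=\bar f$, and $\mathbb P=\nabla\Delta^{-1}\nabla\cdot$.

The kernel $\mathcal K_\mu$ of $e^{it\Lambda}P_{\le16\mu}^2$ obeys the standard dispersive bound ([IP, §2], [HY, Lemma 2.1])
$$|\mathcal K_\mu(t,x)|\lesssim\mu^2\langle t\rangle^{-1}. \tag{2.1}$$
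The usual $TT^*$ argument gives, for $\hat u$ supported in $|\xi|\le16\mu$,
$$\|e^{it\Lambda}u\|_{L^qL^r}\lesssim\mu\|u\|_2,\qquad \tfrac1q+\tfrac1r=\tfrac12,\quad q>2. \tag{2.2}$$

### Local norms

Let $\kappa=\langle x\rangle^{-3}$ and define
$$\mathsf Lf(x)=\|f\|_{L^2(B(x,1))},\qquad \mathsf L^*f=\kappa*\mathsf Lf,\qquad \{f\}=(\kappa*|f|^2)^{1/2}.$$
We use the following elementary facts freely:
$$\mathsf Lf\lesssim\mathsf L^*f\lesssim\{f\},\quad \{f\}^2\sim\kappa*(\mathsf Lf)^2,\quad \|\mathsf Lf\|_2\sim\|f\|_2,\quad \int|fg|\lesssim\int\mathsf Lf\,\mathsf Lg,$$
$$\|\{f\}\|_\ell\lesssim\min(\|f\|_2,\|f\|_\ell)\ \ (2\le\ell\le\infty),\qquad |\partial^\alpha f_\nu|\lesssim\nu^{1+|\alpha|}\{f_\nu\}.$$
The values of $\{f\}$ on a unit ball are comparable.

Suppose $W$ is a nonnegative linear combination of functions $\{f\}$ and $\{f\}\{g\}$. Since $\kappa*\kappa\lesssim\kappa$, Cauchy–Schwarz gives $\kappa*W\lesssim W$. Thus **for such $W$, the bound $\mathsf Lu\lesssim W$ implies $\mathsf L^*u\lesssim W$.**

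For $k\in\{0,1,2\}$, let $T_b(X_1,\dots,X_k,Y)$ be the multilinear Fourier multiplier with symbol $b(\eta,\xi)$. Here $\eta\in\mathbb R^{2k}$ lists the frequencies of the $X_j$, and $\xi$ is the frequency of $Y$. Symbols may be tensor valued. Set
$$\|b\|_*=\max_{|\alpha|\le9}\sup_\xi\|\partial_{\eta,\xi}^\alpha b(\cdot,\xi)\|_{L^2_\eta},$$
with the absolute value in place of the $L^2_\eta$ norm if $k=0$.

**Lemma 2.1.** $\mathsf LT_b(X_1,\dots,X_k,Y)\lesssim\|b\|_*\,\mathsf L^*Y\prod_j\mathsf L^*X_j$.

*Proof.* Pair the output with $u\in L^2$, and apply Cauchy–Schwarz to the factors $|b\hat Y|$ and $|\hat u(\xi+\sum\eta_j)|\prod|\hat X_j|$. This bounds $T_b:(L^2)^{k+1}\to L^2$ by $C\sup_\xi\|b\|_{L^2_\eta}$.

Now restrict the output, with variable $x$, to a unit square centered at $z$. Restrict the inputs, with variables $y_j$, to unit squares centered at $z_j$. Multiplying the kernel by a component of $x-y_j$ differentiates the symbol. Write
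$$z-z_j=(z-x)+(x-y_j)+(y_j-z_j),$$
and use this up to three times for each input. The restricted operator then has norm $\lesssim\|b\|_*\prod_j\langle z-z_j\rangle^{-3}$. Sum over the squares. ∎

### The phases

From now on, bilinear symbols are considered on regions $\langle\eta\rangle\lesssim\langle\xi\rangle$. We write $b=\mathcal O(W)$ if, for all $\alpha$,
$$|\partial^\alpha b|\lesssim_\alpha W,\qquad |\partial^\alpha\nabla_\xi b|\lesssim_\alpha W\langle\eta\rangle/\langle\xi\rangle.$$
These classes are multiplicative. For signs $\iota,\iota'$, put
$$\Phi_{\iota\iota'}=\langle\xi+\eta\rangle-\iota\langle\eta\rangle-\iota'\langle\xi\rangle,\qquad \Theta=\frac{\langle\eta\rangle}{1+|\xi\wedge\eta|^2/\langle\xi\rangle^2}.$$

**Lemma 2.2.** We have $1/\Phi_{\iota+}=\mathcal O(\Theta)$ and $1/\Phi_{\iota-}=\mathcal O(\Theta\langle\eta\rangle/\langle\xi\rangle)$. On the region considered, $\|\Theta\|_{L^2(|\eta|\lesssim\mu)}\lesssim\mu^{3/2}$ uniformly in $\xi$.

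*Proof.* The product of the four phases is $-\mathcal D$, where
$$\mathcal D=3+4(|\xi|^2+\xi\cdot\eta+|\eta|^2)+4(\xi\wedge\eta)^2\sim\langle\xi\rangle^2+(\xi\wedge\eta)^2.$$
All derivatives of $\xi\wedge\eta$ are $O(\mathcal D^{1/2})$, and those involving $\xi$ are $O(\langle\eta\rangle)$. Hence $\mathcal D=\mathcal O(\mathcal D)$ and $1/\mathcal D=\mathcal O(1/\mathcal D)$.

Also $\Phi_{\iota-}=\mathcal O(\langle\xi\rangle)$ and $\Phi_{\iota+}=\mathcal O(\langle\eta\rangle)$. For the latter, use the mean value theorem if $|\eta|\le|\xi|/2$, and $\langle\eta\rangle\sim\langle\xi\rangle$ otherwise. Now write $1/\Phi$ as the product of the other three phases divided by $-\mathcal D$.

The last assertion follows for $|\xi|\ge1$ by integrating first in the direction perpendicular to $\xi$. If $|\xi|\le1$, then $|\eta|\lesssim1$ and it is trivial. ∎

Inserting the cutoff $\varphi(\eta/2\mu)$ in Lemma 2.1, we obtain
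$$\mathsf LT_b(X_\mu,Y)\lesssim \mathsf L^*X_\mu\,\mathsf L^*Y\cdot\begin{cases}\mu^2,&b=\mathcal O(\langle\eta\rangle),\\ \mu^{5/2},&b=\mathcal O(\langle\eta\rangle\Theta).\end{cases} \tag{2.3}$$
This uses only the first inequality in the definition of $\mathcal O$.

## 3. The equation and its majorants

Let $\sigma=\int_1^n\sqrt{p'(n')}\,dn'/n'$ and $\beta=\sqrt{p'(n)}-1$. Then $\rho=\sigma+O(\sigma^2)$ and $\beta=\beta_*\sigma+O(\sigma^2)$ are smooth functions of $\sigma$, where $\beta_*$ is a constant. The system becomes
$$\begin{aligned}&\partial_t\sigma+v\cdot\nabla\sigma+(1+\beta)\nabla\cdot v=0,\\ &\partial_tv+v\cdot\nabla v+(1+\beta)\nabla\sigma=E,\qquad \partial_tE=-\mathbb P(nv).\end{aligned}$$
This is a symmetric hyperbolic system with a source of order zero. It propagates the constraints $\nabla\cdot E=\rho$ and $\operatorname{curl}E=\operatorname{curl}v=0$.

We use its classical local theory ([K]; compare [IP, §3] and [LW, §4]). For $s>2$ there is a unique local $H^s$ solution, which depends continuously on the data. It continues, with any additional Sobolev regularity of its data, as long as its $H^4$ norm stays small.

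Define
$$Z=\Lambda^{-1}(E-\nabla\sigma)+iv=-\nabla|D|^{-1}h+\Lambda^{-1}\nabla(\rho-\sigma). \tag{3.1}$$
Then $(\partial_t-i\Lambda)Z=N$, where
$$N=\Lambda^{-1}\big(-\mathbb P(\rho v)+\nabla(v\cdot\nabla\sigma+\beta\nabla\cdot v)\big)-i(v\cdot\nabla v+\beta\nabla\sigma). \tag{3.2}$$
Thus $N=\mathcal N(V,V)$ for a symmetric bilinear form $\mathcal N$ in $V=(\rho,\sigma,\beta,v)$. Also $N=\mathbb P\tilde N$, where $\tilde N$ is (3.2) with $\mathbb P$ deleted.

In Sections 3 and 4 we consider an $H^s$ solution with
$$\|\sigma\|_{H^4}+\|Z\|_{H^4}\le\varepsilon_1, \tag{3.3}$$
where $\varepsilon_1$ is a small fixed constant. Moser's inequality gives, for $0\le s'\le s$,
$$\|\rho-\sigma\|_{H^{s'}}\lesssim\|\rho\|_\infty\|\rho\|_{H^{s'}},\qquad \|\sigma\|_{H^{s'}}\lesssim\|h\|_{H^{s'}}\sim\|Z\|_{H^{s'}}. \tag{3.4}$$

Put $\sigma_*=\Lambda^{-1}\nabla\cdot\operatorname{Re}Z=\sigma+\Lambda^{-2}(\rho-\sigma)$, and split
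$$V=V^{\rm lin}+d,\qquad V^{\rm lin}=(\sigma_*,\sigma_*,\beta_*\sigma_*,\operatorname{Im}Z).$$

Fix an integer $K>s+1$, let $k(t)=\min(t^2,t^K)$, and define
$$e_\lambda=\sum_\nu k(\nu/\lambda)\{Z_\nu\},\qquad m=\sum_\nu\nu^{7/2}\{Z_\nu\}.$$
Summing geometric series gives
$$e_{2\lambda}\sim e_\lambda,\qquad \sum_{\nu\gtrsim\lambda}\nu e_\nu\lesssim\lambda e_\lambda,\qquad \sum_\nu\nu^{7/2}e_\nu\lesssim m\lesssim\varepsilon_1. \tag{3.5}$$

**Lemma 3.1.**

(a) $\mathsf LV_\lambda\lesssim e_\lambda$ and $\mathsf Ld_\lambda\lesssim me_\lambda$. In particular, $\sum_\lambda|V_\lambda|\lesssim m$.

(b) $\mathsf LN_\lambda\lesssim\lambda me_\lambda$ for $\lambda\ge2$, and $\mathsf L\nabla N_1\lesssim m^2$.

(c) The function $M=m^2+\{N_1\}$ satisfies $\sum_\mu\mu^{5/2}\mathsf L^*N_\mu\lesssim M$, and $\|M\|_\ell\lesssim\|m\|_{2\ell}^2$ for $2\le\ell<\infty$.

*Proof.* (a) Define $e'_\lambda,m'$ like $e_\lambda,m$, with $\sigma$ in place of $Z$. For smooth $F$ with $F(0)=F'(0)=0$, use Meyer's telescoping formula
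$$F(\sigma)=\sum_\nu\sigma_\nu F^{\nu},\qquad F^{\nu}=\int_0^1F'\Big(\sum_{\nu'<\nu}\sigma_{\nu'}+\theta\sigma_\nu\Big)d\theta.$$
The chain rule gives $|\partial^\alpha F^\nu|\lesssim\nu^{|\alpha|}m'$. Therefore $\mathsf L\partial^\alpha(\sigma_\nu F^\nu)\lesssim\nu^{|\alpha|}m'\{\sigma_\nu\}$. Taking $|\alpha|=0$ and $|\alpha|=K$, and using Lemma 2.1, we get
$$\mathsf LP_\lambda F(\sigma)\lesssim m'\sum_\nu\min(1,(\nu/\lambda)^K)\{\sigma_\nu\}\le m'e'_\lambda. \tag{3.6}$$

Since $\sigma=\sigma_*-\Lambda^{-2}(\rho-\sigma)$, it follows that $\{\sigma_\nu\}\lesssim\{Z_\nu\}+\varepsilon_1\nu^{-2}e'_\nu$. The inequality $k(t)k(t')\le k(tt')$ gives $k(\nu/\lambda)e'_\nu\le e'_\lambda$. Summing in $\nu$ yields $e'_\lambda\lesssim e_\lambda+\varepsilon_1e'_\lambda$. Hence $e'_\lambda\lesssim e_\lambda$ and $m'\lesssim m$.

Each component of $d$ is a sum of terms $F(\sigma)$ and $\Lambda^{-2}F(\sigma)$, so (3.6) proves (a).

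(b), (c) The symbol of $\tilde N$ and all its derivatives are $O(\langle\eta\rangle+\langle\xi\rangle)$. Apply Lemma 2.1 with the lower frequency in the $\eta$ slot:
$$\mathsf L\tilde N_\lambda\lesssim\sum_{\nu\gtrsim\lambda}\sum_{\mu\le\nu}\mu\nu\,e_\mu e_\nu\lesssim\lambda me_\lambda.$$
In particular, $|\tilde N_1|\lesssim m^2$. To conclude, use three properties of $\mathbb P$: its symbol is smooth away from $0$, the kernel of $\nabla\mathbb PP_{\le2}$ is $O(\kappa)$, and $\mathbb P$ is bounded on $L^\ell$. ∎

## 4. Normal forms

Let $\lambda\ge\lambda_0:=2^{10}$ and $V_{\rm lo}=P_{\le\lambda/64}V$. Let $\Pi$ be a real smooth frequency cutoff at scale $\lambda$, equal to $1$ on $\lambda/8\le|\xi|\le8\lambda$ and supported in $\lambda/16\le|\xi|\le16\lambda$. Define the scalar operators
$$\mathcal T^0=\Pi(-v_{\rm lo}\cdot\nabla+i\beta_{\rm lo}\Lambda)\Pi,\qquad \mathcal T=\tfrac12\big(\mathcal T^0-(\mathcal T^0)^*\big).$$
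The operator $\mathcal T$ is skew-adjoint. It has the form $\mathcal Tu=T_\tau(V,u)$, where $|\partial^\alpha\tau|\lesssim\lambda^{1-|\alpha|}$. In particular,
$$\mathsf L\mathcal Tu\lesssim\lambda m\,\mathsf L^*u. \tag{4.1}$$

Below, $a$ is a scalar symbol with $|\partial^\alpha a|\lesssim_\alpha\lambda^{-|\alpha|}$. All constructions are linear in $a$. The constants in the resulting estimates are bounded by a multiple of finitely many of the seminorms $\lambda^{|\alpha|}\|\partial^\alpha a\|_\infty$.

**Lemma 4.1.** If $a$ is supported in $\lambda/4\le|\xi|\le4\lambda$, then
$$a(D)N=\mathcal Ta(D)Z+\sum_{\iota,\iota'}T_{f_{\iota\iota'}}(Z^\iota,Z^{\iota'})+R_0,\qquad \mathsf LR_0\lesssim m^2e_\lambda.$$
The symbols $f_{\iota\iota'}$ are $\mathcal O(\langle\eta\rangle)$, vanish at $\eta=0$, and are supported where
$$\langle\eta\rangle\lesssim\langle\xi\rangle,\qquad |\xi|\ge\lambda/64,\qquad \operatorname{dist}(\xi+\eta,\operatorname{supp}a)\le\lambda/32.$$
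Consequently, by (2.3),
$$\mathsf L\big(a(D)N-\mathcal Ta(D)Z\big)\lesssim me_\lambda. \tag{4.2}$$

*Proof.* Let $V_{\rm hi}=V-V_{\rm lo}$. Since $a(D)\mathcal N(V_{\rm lo},V_{\rm lo})=0$,
$$a(D)N=2a(D)\mathcal N(V_{\rm lo},V)+a(D)\mathcal N(V_{\rm hi},V_{\rm hi}).$$
In the last term the input frequencies are comparable and at least $\lambda/64$. Its symbol therefore has the stated properties.

The first term has symbol $\varphi(64\eta/\lambda)\mathfrak n(\eta,\xi)$, where $|\partial^\alpha\mathfrak n|\lesssim\lambda^{1-|\alpha|}$. Replacing $\mathfrak n(\eta,\xi)$ by $\mathfrak n(0,\xi)$ produces an error which is $\mathcal O(\langle\eta\rangle)$ and vanishes at $\eta=0$.

To identify the frozen term, let $V^c=(\rho^c,\sigma^c,\beta^c,v^c)$ be constant. Using $\mathbb P(\rho v^c)=v^c\cdot\nabla E$ and $\nabla\nabla\cdot v=\Delta v$, we find
$$2\mathcal N(V^c,V)=-v^c\cdot\nabla Z+i\beta^c\Lambda Z+(\beta^c-\rho^c)\Lambda^{-1}v-i\beta^cE.$$
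So the frozen term equals
$$\mathcal T^0a(D)Z+(\beta_{\rm lo}-\rho_{\rm lo})a(D)\Lambda^{-1}v-i\beta_{\rm lo}a(D)\nabla\Delta^{-1}\rho. \tag{4.3}$$
The last two terms have symbols $\mathcal O(1)$. Moreover,
$$\mathcal T-\mathcal T^0=\tfrac12\Pi\big(-(\nabla\cdot v_{\rm lo})+i[\Lambda,\beta_{\rm lo}]\big)\Pi$$
has a symbol which is $\mathcal O(\langle\eta\rangle)$ and vanishes at $\eta=0$.

Now substitute $V=V^{\rm lin}+d$ in every term except $\mathcal Ta(D)Z$. The terms without $d$ define the $f_{\iota\iota'}$. The contributions of the last two terms of (4.3) vanish at $\eta=0$ because $\sigma_*$ is a divergence. The terms containing $d$ form $R_0$. By (2.3), (3.5) and Lemma 3.1,
$$\mathsf LR_0\lesssim m\sum_\mu\sum_{\nu\gtrsim\lambda}\mu^2e_\mu e_\nu\lesssim m^2e_\lambda.\qquad∎$$

**Lemma 4.2.** If $b=\mathcal O(\langle\eta\rangle\Theta)$ is supported in $|\eta|\lesssim|\xi|\sim\lambda$, then
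$$\mathsf L\big(T_b(X_\mu,\mathcal Tu)-\mathcal TT_b(X_\mu,u)\big)\lesssim\mu^{7/2}m\,\mathsf L^*X_\mu\,\mathsf L^*u.$$

*Proof.* Let $\zeta$ be the frequency of $V$. The trilinear symbol is
$$\big(b(\eta,\xi+\zeta)-b(\eta,\xi)\big)\tau(\zeta,\xi)+b(\eta,\xi)\big(\tau(\zeta,\xi)-\tau(\zeta,\xi+\eta)\big).$$
Localize to $|\eta|\lesssim\mu$ and $|\zeta|\lesssim\nu$. The two terms, and their derivatives, are bounded by multiples of $\nu\mu^2\int_0^1\Theta(\eta,\xi+\theta\zeta)\,d\theta$ and $\mu^2\Theta$ respectively. By Lemma 2.2, the norm $\|\cdot\|_*$ of the localized symbol is $\lesssim\mu^{7/2}\nu^2$. Apply Lemma 2.1 and $\sum\nu^2e_\nu\lesssim m$. ∎

**Proposition 4.3.** If $a$ is supported in $\lambda/2\le|\xi|\le2\lambda$, there is a function $w$, with Fourier support in $|\xi|\le4\lambda$, such that
$$(\partial_t-i\Lambda-\mathcal T)w=R,\qquad \mathsf L(w-a(D)Z)\lesssim me_\lambda,\qquad \mathsf LR\lesssim m^2e_\lambda.$$
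In particular,
$$\int|R||w|\,dx\lesssim\|me_\lambda\|_2^2. \tag{4.4}$$

*Proof.* Put $b=b_{\iota\iota'}=-if_{\iota\iota'}/\Phi_{\iota\iota'}$ and
$$w=a(D)Z+\sum_{\iota,\iota'} T_b(Z^\iota,Z^{\iota'}).$$
By Lemmas 2.1 and 2.2,
$$\mathsf LT_b(X_\mu,Y_\nu)\lesssim\mu^{5/2}\,\mathsf L^*X_\mu\,\mathsf L^*Y_\nu, \tag{4.5}$$
with an extra factor $\mu/\nu$ if $\iota'=-$. Only frequencies $\nu\gtrsim\max(\mu,\lambda)$ with $\nu\ge2$ contribute. This proves the bound for $w-a(D)Z$.

The choice of $b$ cancels the quadratic terms in the equation for $w$, leaving
$$R=R_0+\sum_{\iota,\iota'}\Big(T_b(N^\iota,Z^{\iota'})+T_b(Z^\iota,N^{\iota'})-\mathcal TT_b(Z^\iota,Z^{\iota'})\Big).$$

In the first term of the sum, the pieces $N_\mu$ with $\mu\ge2$ contribute at most $C\sum\mu^{7/2}me_\mu e_\lambda\lesssim m^2e_\lambda$. For $N_1$, use $b(0,\xi)=0$ to write $b=\eta\cdot\int_0^1\nabla_\eta b(\theta\eta,\xi)\,d\theta$. Only $\nabla N_1$ then appears, and Lemma 3.1(b) gives the same bound.

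In the other two terms, decompose $Z^\iota=\sum_\mu Z^\iota_\mu$. There are three cases.

*Case $\iota'=-$.* The extra factor $\mu/\nu$ in (4.5) compensates the factor $\nu$ in Lemma 3.1(b) and the factor $\lambda$ in (4.1). Each term contributes at most $C\mu^{7/2}e_\mu me_\lambda$.

*Case $\iota'=+$, $\mu>\lambda/256$.* Here $\lambda\lesssim\nu\sim\mu$, so (4.5) gives the same bound directly.

*Case $\iota'=+$, $\mu\le\lambda/256$.* Here $\lambda/3\le|\xi|\le3\lambda$. Choose a symbol $a'$ as in Lemma 4.1, equal to $1$ on this set, and let $Z'=a'(D)Z$. The two terms equal
$$T_b\big(Z^\iota_\mu,\,a'(D)N-\mathcal TZ'\big)+\big(T_b(Z^\iota_\mu,\mathcal TZ')-\mathcal TT_b(Z^\iota_\mu,Z')\big).$$
By (4.2), (2.3) and Lemma 4.2, they contribute at most $C\mu^{7/2}e_\mu me_\lambda$.

Summing in $\mu$ with (3.5) proves the bound for $R$. Finally, (4.4) follows from $\mathsf Lw\lesssim e_\lambda$. ∎

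Next we remove $\mathcal T$, at the cost of one derivative in the cubic terms.

**Proposition 4.4.** For every $\lambda\ge1$ there are functions $y^\lambda,z^\lambda$, with $y^\lambda$ Fourier supported in $|\xi|\le16\lambda$, such that
$$\{Z_\lambda\}\lesssim\{y^\lambda\}+\{z^\lambda\},\qquad \|y^\lambda\|_2=\|Z_\lambda+z^\lambda\|_2,\qquad \|z^\lambda\|_2\lesssim\|me_\lambda\|_2, \tag{4.6}$$
$$\|(\partial_t-i\Lambda)y^\lambda\|_2\lesssim\lambda\|Me_\lambda\|_2,\qquad \|y^\lambda-Z_\lambda\|_2\lesssim\lambda\|m\|_\infty\|e_\lambda\|_2. \tag{4.7}$$

*Proof.* **Low frequencies.** Suppose $\lambda<\lambda_0$. Substituting $V=V^{\rm lin}+d$ in $\tilde N_\lambda$ gives
$$N_\lambda=\mathbb P\Big(\sum_{\iota,\iota'} T_{f_{\iota\iota'}}(Z^\iota,Z^{\iota'})+R_0\Big),\qquad \mathsf LR_0\lesssim m^2e_\lambda.$$
Here $f_{\iota\iota'}=\mathcal O(\langle\eta\rangle)$, and $\langle\eta\rangle\sim\langle\xi\rangle$ on its support. With $b=-if/\Phi$, set
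$$z^\lambda=\mathbb P\sum T_b(Z^\iota,Z^{\iota'}),\qquad y^\lambda=Z_\lambda+z^\lambda.$$
Then
$$(\partial_t-i\Lambda)y^\lambda=\mathbb P\Big(R_0+\sum\big(T_b(N^\iota,Z^{\iota'})+T_b(Z^\iota,N^{\iota'})\big)\Big).$$
All claims follow from (2.3), Lemma 3.1(c), and the $L^2$ boundedness of $\mathbb P$.

**High frequencies.** Suppose $\lambda\ge\lambda_0$. Take $w$ from Proposition 4.3 with $a(D)=P_\lambda$, and put $z^\lambda=w-Z_\lambda$. Write $T_\tau(V^{\rm lin},\cdot)=\sum_\iota T_{\tau_\iota}(Z^\iota,\cdot)$, and define
$$G=\sum_\iota T_{g_\iota}(Z^\iota,\cdot),\qquad g_\iota=i\tau_\iota/\Phi_{\iota+}=\mathcal O(\lambda\Theta),\qquad y^\lambda=e^{-G}w.$$

The operator $T_\tau(V^{\rm lin},\cdot)$ is skew-adjoint for every complex field $Z$. This means that $\overline{\tau_\iota(-\eta,\xi+\eta)}=-\tau_{-\iota}(\eta,\xi)$. Since $\Phi_{\iota+}(-\eta,\xi+\eta)=-\Phi_{-\iota,+}(\eta,\xi)$, the $g_\iota$ satisfy the same relation. So $G$ is skew-adjoint. Also $\|G\|_{2\to2}\lesssim\lambda\|m\|_\infty$, and the range of $G$ has Fourier support in $|\xi|\le16\lambda$.

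We claim that
$$\{e^{\theta G}u\}\lesssim\{u\},\qquad |\theta|\le1. \tag{4.8}$$
Commuting $G$ with $x_j$ differentiates $g_\iota$ in $\xi$, which replaces the factor $\lambda$ by $\langle\eta\rangle$. By (2.3), the first and second commutators of $G$ with the coordinates have $L^2$ operator norm $\lesssim\|m\|_\infty$. By Duhamel's formula and unitarity, those of $e^{\theta G}$ are $O(1)$.

Hence $e^{\theta G}$ is bounded on $L^2(\langle x-x_0\rangle^4dx)$, uniformly in $x_0$ and $\lambda$. By duality it is bounded on $L^2(\langle x-x_0\rangle^{-4}dx)$. Interpolation with $L^2$ gives (4.8).

This proves (4.6) and the second bound in (4.7). For the first, note that
$$[\partial_t-i\Lambda,G]=\mathcal T+\mathcal S,\qquad \mathcal S=\sum_\iota T_{g_\iota}(N^\iota,\cdot)-T_\tau(d,\cdot).$$
Lemmas 2.1, 2.2, 3.1 and 4.2 give
$$\mathsf L(\mathcal Su)+\mathsf L([\mathcal T,G]u)\lesssim\lambda M\{u\}.$$
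We have
$$[\partial_t-i\Lambda,e^{-G}]=-\int_0^1e^{-\theta G}(\mathcal T+\mathcal S)e^{-(1-\theta)G}d\theta.$$
For $\Gamma(\theta)=e^{-\theta G}\mathcal Te^{-(1-\theta)G}$, use the identity $\Gamma(1)-\int_0^1\Gamma=\int_0^1\theta\Gamma'$. It gives
$$(\partial_t-i\Lambda)y^\lambda=e^{-G}R+\int_0^1e^{-\theta G}\big(\theta[\mathcal T,G]-\mathcal S\big)e^{-(1-\theta)G}w\,d\theta.$$
Now use unitarity, (4.8), and $\{w\}\lesssim e_\lambda$. ∎

## 5. The bootstrap: energy and Strichartz bounds

Set
$$\delta=\min\big(\tfrac18,\tfrac{s_0-5}4\big),\qquad s_1=5+3\delta,\qquad r=12/\delta,\qquad \tfrac1q=\tfrac12-\tfrac1r.$$
For nonzero data, define
$$c_\lambda=\sum_\nu\min\big((\nu/\lambda)^{s_1},(\nu/\lambda)^{s+1}\big)\|Z_\nu(0)\|_2,\qquad \varepsilon=c_1.$$
Then $\|Z_\lambda(0)\|_2\le c_\lambda$, $\varepsilon\lesssim\|h_0\|_{H^{s_0}}$, and
$$2^{-s-1}c_\lambda\le c_{2\lambda}\le2^{-s_1}c_\lambda,\qquad \sum\lambda^{2s}c_\lambda^2\lesssim\|h_0\|_{H^s}^2. \tag{5.1}$$

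Assume that on $[0,T]$ the solution satisfies (3.3) and, for all $\lambda$,
$$\|Z_\lambda\|_{L^\infty L^2}+\lambda^{-3/2-\delta}\|\{Z_\lambda\}\|_{L^qL^r}\le Ac_\lambda,\qquad \|m\{Z_\lambda\}\|_{L^2L^2}\le c_\lambda. \tag{5.2}$$
Here $A$ is large and $\varepsilon\le A^{-3}$. Implicit constants are independent of $A$ and $T$.

**Proposition 5.1.** Under these assumptions,
$$\|Z_\lambda\|_{L^\infty L^2}+\lambda^{-3/2-\delta}\|\{Z_\lambda\}\|_{L^qL^r}\lesssim c_\lambda, \tag{5.3}$$
$$\|m\{Z_\lambda\}\|_{L^2L^2}\lesssim\varepsilon c_\lambda. \tag{5.4}$$

We prove (5.3) here and (5.4) in Section 6.

By (5.1), $\sum_\nu k(\nu/\lambda)\nu^jc_\nu\lesssim\lambda^jc_\lambda$ for $0\le j\le2$. So the bounds (5.2) hold for $e_\lambda$ as well, up to constants. Interpolating, and using $4q/r\le\delta$, we get
$$\|e_\lambda\|_{L^\ell L^{\tilde\ell}}\lesssim A\lambda^\delta c_\lambda\qquad\text{for }\ \ell\ge r/2,\quad \tfrac1\ell+\tfrac1{\tilde\ell}=\tfrac12. \tag{5.5}$$
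Since $c_\lambda\le\varepsilon\lambda^{-5-3\delta}$ and the values of $m$ on unit balls are comparable,
$$\|m\|_{L^\infty L^\infty}+\|m\|_{L^qL^r}+\|m\|_{L^qL^\infty}\lesssim A\varepsilon. \tag{5.6}$$
Consequently,
$$\|me_\lambda\|_{L^\infty L^2}+\|me_\lambda\|_{L^2L^2}\lesssim c_\lambda. \tag{5.7}$$
Lemma 3.1(c) gives $\|M\|_{L^{q/2}L^{r/2}}\lesssim A^2\varepsilon^2$. Combining this with (4.7), and with (5.5) for $\ell=r/2$, yields
$$\|(\partial_t-i\Lambda)y^\lambda\|_{L^1L^2}\lesssim A^3\varepsilon^2\lambda^{1+\delta}c_\lambda\le\lambda^{1+\delta}c_\lambda. \tag{5.8}$$

**Energy.** For $\lambda\ge\lambda_0$, let $w=Z_\lambda+z^\lambda$. Since $i\Lambda+\mathcal T$ is skew-adjoint, (4.4), (4.6) and (5.7) give
$$\|y^\lambda(t)\|_2^2=\|w(t)\|_2^2\lesssim\|w(0)\|_2^2+\|me_\lambda\|_{L^2L^2}^2\lesssim c_\lambda^2.$$
For $\lambda<\lambda_0$, the same bound for $y^\lambda$ follows from (5.8). Thus, for all $\lambda$,
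$$\|y^\lambda\|_{L^\infty L^2}+\|Z_\lambda\|_{L^\infty L^2}+\|e_\lambda\|_{L^\infty L^2}\lesssim c_\lambda. \tag{5.9}$$

**Transfer of linear estimates.** Let $\mathcal X$ be either $L^qL^r$ or a weighted space-time $L^2$ space. Suppose that $\|e^{it\Lambda}u\|_{\mathcal X}\le B\|u\|_2$ whenever $\hat u$ is supported in $|\xi|\le16\lambda$. Then
$$\|y^\lambda\|_{\mathcal X}\lesssim B\lambda^{(1+\delta)/2}c_\lambda. \tag{5.10}$$
Indeed, by (5.8) we can split $[0,T]$ into $O(\lambda^{1+\delta})$ intervals, on each of which the forcing has $L^1L^2$ norm at most $c_\lambda$. On each interval, Duhamel's formula, Minkowski's inequality and (5.9) give the bound $CBc_\lambda$. Summing in $\ell^q$ or $\ell^2$ proves (5.10).

**Strichartz bound.** By (2.2) and (5.10), $\|y^\lambda\|_{L^qL^r}\lesssim\lambda^{3/2+\delta}c_\lambda$. By (4.6) and (5.7),
$$\|\{z^\lambda\}\|_{L^qL^r}+\|\{z^\lambda\}\|_{L^2L^\infty}\lesssim c_\lambda. \tag{5.11}$$
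Together with (4.6), this proves (5.3). From now on, (5.5) and (5.6) hold without the factor $A$.

## 6. The bilinear estimate

Fix $\mu\ge1$ and $\lambda\ge\lambda_0\mu$, and put $\vartheta=2^{-14}\mu^{-2}$. We first show that $Z_\lambda$ spends little time inside cones of speed $1-4\vartheta$.

**Lemma 6.1 (minimal velocity).** There is a constant $L$, independent of $\mu,\lambda,T$, with the following property. Let $I\subset[0,T]$ be an interval such that
$$\int_I\|me_\lambda\|_2^2\,dt\le\mu^{-L}c_\lambda^2. \tag{6.1}$$
Then, for all $t_0\in I$ and $x_0\in\mathbb R^2$,
$$\int_I\int_{|x-x_0|\le(1-4\vartheta)|t-t_0|}\frac{|Z_\lambda(t,x)|^2}{\langle t-t_0\rangle}\,dx\,dt\lesssim\log(2\mu)\,c_\lambda^2.$$

*Proof.* Translate $(t_0,x_0)$ to the origin. We treat $t>0$. Reversing time changes the signs of $\Lambda$, $\mathcal T$ and $R$, and the same proof then applies with the vectors $\omega_j$ below replaced by $-\omega_j$. Exponents denoted by $C$ are independent of $L$.

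*Step 1: angular decomposition.* Choose $O(\mu^2)$ unit vectors $\omega_j$ and real smooth functions $\gamma_j$ on the circle with $\sum\gamma_j^2=1$. We require that $\gamma_j$ be supported within $\vartheta/2$ of $-\omega_j$, and that its derivatives of order $l$ be $O(\vartheta^{-l})$. Put $u_j=\gamma_j(D/|D|)Z_\lambda$.

Proposition 4.3 provides corresponding functions $w_j,R_j$. By (5.9),
$$\|w_j-u_j\|_2\lesssim\mu^C\|m\|_\infty c_\lambda,\qquad \int|R_j||w_j|\,dx\lesssim\mu^C\|me_\lambda\|_2^2. \tag{6.2}$$

Since $\lambda\ge2^{10}\mu$, the group velocity $-\xi/\langle\xi\rangle$ lies within $\vartheta$ of $\omega_j$ on the support of $\hat u_j$. Let $\mathfrak v_j(\xi)$ be the nearest-point projection of $-\xi/\langle\xi\rangle-\omega_j$ onto the disc $\overline{B(0,\vartheta)}$. Then $\mathfrak v_j$ is $1$-Lipschitz, $|\mathfrak v_j|\le\vartheta$, and
$$-\Lambda^{-1}Du_j=(\omega_j+\mathfrak v_j(D))u_j. \tag{6.3}$$

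*Step 2: the weights.* Choose a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $1$ on $[3\vartheta,2]$ and supported in $[2\vartheta,3]$, whose derivatives of order $l$ are $O(\vartheta^{-l})$. Set
$$\zeta_j=\zeta(|x/t-\omega_j|),\qquad \psi_j=\int_0^{|x/t-\omega_j|}\zeta(\varrho)^2\,\frac{d\varrho}\varrho.$$
Direct calculation gives
$$0\le\psi_j\lesssim\log2\mu,\qquad (\partial_t+\omega_j\cdot\nabla)\psi_j=-\frac{\zeta_j^2}t,\qquad |\nabla\psi_j|\le\frac{\zeta_j^2}{2\vartheta t}. \tag{6.4}$$

*Step 3: commutators.* Suppose $\psi=\Psi(x/t)$. Assume that $\Psi$ is a constant plus a smooth function supported in a fixed ball, with derivatives bounded by powers of $\mu$. Then $\int|\eta|^l|\hat\psi(\eta)|\,d\eta\lesssim\mu^Ct^{-l}$ for $l=1,2$. Taylor's formula on the Fourier side and Young's inequality give
$$\|[\psi,\mathfrak a(D)]\|_{2\to2}\lesssim\mu^Ct^{-1}\operatorname{Lip}(\mathfrak a) \tag{6.5}$$
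for Lipschitz symbols $\mathfrak a$, and
$$\|[\psi,i\Lambda]+\nabla\psi\cdot\Lambda^{-1}D\|_{2\to2}\lesssim\mu^Ct^{-2}. \tag{6.6}$$

The operator $\mathcal T^0$ is a sum of terms $\Pi\,U\,\mathfrak a(D)$, where $U$ is a function with $|U|\lesssim m$, $|\mathfrak a|\lesssim\lambda$, and $\operatorname{Lip}(\mathfrak a)\lesssim1$. The symbol of $\Pi$ has Lipschitz constant $O(1/\lambda)$. Hence (6.5) implies
$$\|[\psi,\mathcal T]\|_{2\to2}\lesssim\mu^Ct^{-1}\|m\|_\infty. \tag{6.7}$$

*Step 4: monotonicity.* The equation for $w_j$ gives
$$\frac d{dt}\langle\psi_jw_j,w_j\rangle=\big\langle(\partial_t\psi_j+[\psi_j,i\Lambda+\mathcal T])w_j,w_j\big\rangle+2\operatorname{Re}\langle\psi_jR_j,w_j\rangle.$$
Put
$$\mathcal E(t)=(t^{-2}+t^{-1}\|m\|_\infty)c_\lambda^2+\|me_\lambda\|_2^2.$$
Apply (6.6) and (6.7), replace $w_j$ by $u_j$ using (6.2), and then use (6.3) and (6.4). The derivative equals
$$-t^{-1}\|\zeta_ju_j\|_2^2+\operatorname{Re}\langle\nabla\psi_j\cdot\mathfrak v_j(D)u_j,u_j\rangle+O(\mu^C\mathcal E).$$
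By (6.4) and (6.5), the middle term is at most
$$\frac1{2\vartheta t}\|\zeta_j\mathfrak v_j(D)u_j\|_2\|\zeta_ju_j\|_2\le\frac1{2t}\|\zeta_ju_j\|_2^2+O(\mu^Ct^{-2}c_\lambda^2).$$
Summing in $j$, we obtain
$$\frac d{dt}\sum_j\langle\psi_jw_j,w_j\rangle+\frac1{2t}\sum_j\|\zeta_ju_j\|_2^2\le C\mu^C\mathcal E. \tag{6.8}$$

Let $0\le\chi\le1$ be a cutoff of the type in Step 3, equal to $1$ on $|x|\le(1-4\vartheta)t$ and supported in $|x|\le(1-3\vartheta)t$. Every $\zeta_j$ equals $1$ on its support. Commute $\chi$ with $\gamma_j(D/|D|)\Pi$ by (6.5), and use $\sum\gamma_j^2=1$. This gives
$$\int\chi|Z_\lambda|^2\,dx\le\sum_j\|\zeta_ju_j\|_2^2+C\mu^Ct^{-1}c_\lambda^2. \tag{6.9}$$

*Step 5: integration.* By (5.9), the times $t\le2\mu^L$ contribute $O(\log(2\mu)c_\lambda^2)$ to the integral in the lemma.

If $I$ extends beyond $2\mu^L$, use (5.6) to choose $t_1\in[\mu^L,2\mu^L]$ with $\|m(t_1)\|_\infty\lesssim\mu^{-L/q}$. By Hölder's inequality, (5.6) and (6.1),
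$$\int_{I\cap[t_1,\infty)}\mathcal E\,dt\lesssim\mu^{-L/q}c_\lambda^2.$$
Since $\sum_j\|u_j\|_2^2=\|Z_\lambda\|_2^2$, (6.2) and (6.4) give
$$\sum_j\langle\psi_jw_j,w_j\rangle(t_1)\lesssim\log(2\mu)\,(1+\mu^{C-2L/q})\,c_\lambda^2.$$
Choose $L$ so that $L/q$ exceeds all the exponents $C$. Integrate (6.8) from $t_1$, discard the nonnegative final boundary term, and apply (6.9). ∎

**Lemma 6.2.** If $\hat u$ is supported in $|\xi|\le16\mu$, then
$$\big\|\{Z_\lambda\}\,e^{it\Lambda}u\big\|_{L^2([0,T]\times\mathbb R^2)}\lesssim\mu\sqrt{\log2\mu}\;c_\lambda\|u\|_2.$$

*Proof.* Let $W=\{Z_\lambda\}^2$, so that $\|W(t)\|_1\lesssim c_\lambda^2$. Write $\mathbf x=(t,x)$. By $TT^*$, it suffices to prove, for $F\ge0$, that
$$\iint|\mathcal K_\mu(\mathbf x-\mathbf x')|\sqrt{W(\mathbf x)W(\mathbf x')}\,F(\mathbf x)F(\mathbf x')\,d\mathbf x\,d\mathbf x'\lesssim\mu^2\log(2\mu)\,c_\lambda^2\|F\|_2^2. \tag{6.10}$$
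By (5.7), we can split $[0,T]$ into $2^J$ consecutive intervals satisfying (6.1), with $J\lesssim\log2\mu$.

*Times in the same interval $I$.* For $|\xi|\le32\mu$ we have $|\xi|/\langle\xi\rangle\le1-5\vartheta$. Suppose $|x|\ge(1-4\vartheta)|t|$. Then the derivative of $x\cdot\xi+t\langle\xi\rangle$ in the $\xi$ direction $x/|x|$ is at least $\vartheta|t|$, and its higher derivatives are $O(|t|)$. Two integrations by parts give
$$|\mathcal K_\mu(t,x)|\lesssim\mu^2\vartheta^{-4}t^{-2}\lesssim\mu^{10}t^{-2}.$$
So outside the cone $|x|\le(1-4\vartheta)|t|$, the kernel is bounded by $C\min(\mu^2\langle t\rangle^{-1},\mu^{10}t^{-2})$. The time integral of this function is $O(\mu^2\log2\mu)$.

Inside the cone, use (2.1) and Lemma 6.1. That lemma is uniform in $x_0$, so it also holds with $W=\kappa*|Z_\lambda|^2$ in place of $|Z_\lambda|^2$. Altogether,
$$\sup_{\mathbf x\in I\times\mathbb R^2}\int_{I\times\mathbb R^2}|\mathcal K_\mu(\mathbf x-\mathbf x')|W(\mathbf x')\,d\mathbf x'\lesssim\mu^2\log(2\mu)c_\lambda^2.$$
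Now use the evenness of $|\mathcal K_\mu|$ and the inequality
$$2\sqrt{W(\mathbf x)W(\mathbf x')}F(\mathbf x)F(\mathbf x')\le F(\mathbf x)^2W(\mathbf x')+F(\mathbf x')^2W(\mathbf x).$$
Summing over $I$ bounds this part of (6.10).

*Times in different intervals.* Regard the $2^J$ intervals as the leaves of a binary tree, obtained by repeatedly merging adjacent pairs. Two times in different leaves lie in the two children $I',I''$ of a unique node.

The intervals $I',I''$ are adjacent. By (2.1), Cauchy–Schwarz in space, and Hilbert's inequality for the kernel $1/(t+t')$ on $(0,\infty)$, their contribution is at most
$$C\mu^2c_\lambda^2\int_{I'}\int_{I''}\frac{\|F(t)\|_2\|F(t')\|_2}{|t-t'|}\,dt\,dt'\lesssim\mu^2c_\lambda^2\|F\|_{L^2((I'\cup I'')\times\mathbb R^2)}^2.$$
The nodes of one generation are disjoint, and there are $J$ generations. This proves (6.10). ∎

**Proof of (5.4).** We claim that, for all $\mu$ and $\lambda$,
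$$\|\{Z_\mu\}\{Z_\lambda\}\|_{L^2L^2}\lesssim\mu^{3/2+2\delta}c_\mu c_\lambda. \tag{6.11}$$

If $\lambda<\lambda_0\mu$, put the factors in $L^qL^r$ and $L^rL^q$, and use (5.3) and (5.5).

If $\lambda\ge\lambda_0\mu$, then Fubini's theorem, $\kappa*W\lesssim W$, Lemma 6.2 and (5.10) give
$$\|\{y^\mu\}\{Z_\lambda\}\|_{L^2L^2}\lesssim\|y^\mu\{Z_\lambda\}\|_{L^2L^2}\lesssim\mu^{3/2+\delta}c_\mu c_\lambda.$$
By (5.9) and (5.11), also $\|\{z^\mu\}\{Z_\lambda\}\|_{L^2L^2}\lesssim c_\mu c_\lambda$. So (4.6) gives (6.11).

Finally,
$$\|m\{Z_\lambda\}\|_{L^2L^2}\lesssim c_\lambda\sum_\mu\mu^{5+2\delta}c_\mu\lesssim\varepsilon c_\lambda.$$
This completes the proof of Proposition 5.1. ∎

## 7. Proof of the theorem

By the symmetry $(n,v)(t)\mapsto(n,-v)(-t)$, it suffices to consider $t\ge0$. We may assume $h_0\ne0$.

**Smooth data.** Suppose $h_0\in H^\infty$. Divide the left sides of (5.2) by $c_\lambda$. Since $c_\lambda\ge\varepsilon\lambda^{-s-1}$, these ratios tend to zero as $\lambda\to\infty$, locally uniformly in $T$. Their suprema over $\lambda$ are therefore continuous in $T$.

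Fix $A$ large. Then choose $\varepsilon_0$ so that $\varepsilon\le A^{-3}$ and (3.3) holds strictly at $t=0$. The assumptions (3.3) and (5.2) hold for small $T$. Proposition 5.1 strictly improves (5.2). Together with (3.4), it also gives $\|\sigma\|_{H^4}+\|Z\|_{H^4}\lesssim\varepsilon$, which strictly improves (3.3).

By continuity and the local theory, the solution is global, and (5.3) and (5.4) hold on $[0,\infty)$.

**General data.** Approximate $h_0$ in $H^s$ by $P_{\le\nu}h_0$. For each $\lambda$, the corresponding envelopes converge to $c_\lambda$. By continuous dependence and Fatou's lemma, (5.3) and (5.4) hold for the $H^s$ solution on every compact interval of existence. By (5.1) and (3.4),
$$\|h(t)\|_{H^s}^2\lesssim\sum_\lambda\lambda^{2s}c_\lambda^2\lesssim\|h_0\|_{H^s}^2,$$
and the $H^4$ norm stays small. So the solution is global. Uniqueness is part of the local theory.

**The $L^4$ bound.** Interpolating between $L^\infty L^2$ and $L^qL^r$ gives $\|m\|_{L^4L^4}\lesssim\varepsilon$. We have $|Z|+|\rho|+|\sigma|\lesssim m$. By (3.1) and the boundedness of the Riesz transforms on $L^4$, it follows that $\|h\|_{L^4L^4}\lesssim\varepsilon$.

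**Scattering.** For each $\mu$, the function $t\mapsto\|\{Z_\mu(t)\}\|_\infty$ belongs to $L^q(0,\infty)$. It is Lipschitz, because $\partial_tZ_\mu$ is bounded in $L^2$. It therefore tends to zero. Since $\sum\mu^{7/2}c_\mu<\infty$, dominated convergence gives
$$\|m(t)\|_\infty\to0.$$

By (5.8), $e^{-it\Lambda}y^\lambda(t)$ converges in $L^2$ for each $\lambda$. By (4.7), $\|y^\lambda(t)-Z_\lambda(t)\|_2\to0$. So $e^{-it\Lambda}Z_\lambda(t)$ converges in $L^2$. The uniform bound $\|Z_\lambda(t)\|_2\lesssim c_\lambda$ and (5.1) then show that $e^{-it\Lambda}Z(t)$ converges in $H^s$.

Finally, (3.4) and $|\rho|\lesssim m$ give $\|(\rho-\sigma)(t)\|_{H^s}\to0$. By (3.1), $e^{-it\Lambda}h(t)$ converges in $H^s$. ∎
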